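# A holomorphic immersion of a three-dimensional ball quotient of finite volume which is not totally geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a proper holomorphic immersion of a three-dimensional ball quotient of finite volume into an eight-dimensional one which is not totally geodesic. The induced homomorphism of fundamental groups has Zariski dense image. Thus Siu's Immersion Problem has a negative answer for threefolds of finite volume, and the restriction on the codimension in To's extension of the Cao–Mok theorem cannot be dropped in dimension three. The immersion arises from a Veronese map $\mathbb P^3\to\mathbb P^8$, deformed by the Knizhnik–Zamolodchikov connection of the Weyl group of type $F_4$.

&nbsp;

Siu ([Siu], 1984) asked whether a holomorphic embedding between compact ball quotients has to be totally geodesic when its domain has dimension $n\ge2$. Following Koziarz–Mok [KM], we call the corresponding question for immersions the Immersion Problem. Cao–Mok ([CM], 1990) answered it affirmatively for targets of dimension $N<2n$, by transferring to the ball a Chern class identity of Feder [Fe]. To ([To], 1993) obtained the same conclusion, in the same range, for proper immersions between ball quotients of finite volume. Koziarz–Mok applied Feder's identity to submersions. They showed, with no restriction on the codimension, that a holomorphic submersion $B^n\to B^m$, $m\ge2$, equivariant with respect to a lattice is an automorphism.

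For immersions with $N\ge 2n$, total geodesy is known under additional splitting hypotheses (Mok [Mok], Du [Du]). Holomorphic maps between ball quotients which are not totally geodesic do exist: there are the branched coverings of Mostow described by Toledo [Tol], and the forgetful maps of Deraux [De1]. These are not immersions. There are also exotic equivariant embeddings into the infinite-dimensional ball (Monod [Mon]). We know of no earlier example, with domain of dimension at least three, of an immersion between ball quotients of finite volume which is not totally geodesic.

In this article we give such an example, with $n=3$ and $N=8$. In the dual setting of projective spaces, the simplest nonlinear immersions are the Veronese maps, and our construction carries one of them over to the ball. Couwenberg–Heckman–Looijenga [CHL] deform the projective structure of $\mathbb P(E)$, where $E$ is the reflection representation of a finite reflection group, into a complex hyperbolic structure. They do so by means of a flat connection with poles on the mirrors. The same connection is defined on every representation of the group, in particular on the harmonic quadrics. We express the Veronese map in a flat frame. For the group $F_4$ the result is an immersion of the whole 3-ball, and its monodromy preserves a Lorentzian lattice over the Eisenstein integers. A maximum principle then shows that the image lies in the 8-ball. A related use of braid monodromy to produce period maps into balls is made by Deroin–Marché [DM] on moduli spaces of curves.

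Our manifolds are noncompact, and we do not claim that the immersion is injective. Siu's question in its original form, on embeddings between compact quotients, is not settled here.

## §1 Statement of the result and construction of the map

We write $\omega_k=-\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log(1-\|z\|^2)$ on the unit ball $B^k$, and $\omega_X$ for the induced form on a quotient $X$.

**Theorem 1.** *There exist torsion-free lattices $\Gamma'\subset\operatorname{Aut}(B^3)$ and $\Lambda'\subset\operatorname{Aut}(B^8)$ and a proper holomorphic immersion*
$$f:X=B^3/\Gamma'\longrightarrow Y=B^8/\Lambda'$$
*which is not totally geodesic. More precisely, the image of a lifting $F:B^3\to B^8$ lies in no hyperplane, the group $f_*\Gamma'$ is Zariski dense in $\operatorname{Aut}(B^8)$, and $f^*\omega_Y$ is cohomologous to $\frac23\omega_X$.*

Let $E=\mathbb C^4$, with standard basis $(\varepsilon_i)$ and bilinear form $(x,y)=x^ty$. Consider the 24 unit vectors, taken up to sign,
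$$\varepsilon_i,\qquad \tfrac12(\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4),\qquad \tfrac1{\sqrt2}(\varepsilon_i\pm\varepsilon_j)\quad(i<j).$$
Their orthogonal hyperplanes $H$ are called the *mirrors*. We write $n_H$ for the unit normal, $\alpha_H=(n_H,\cdot)$, and $s_H$ for the reflection in $H$. The $s_H$ generate the Weyl group $W$ of type $F_4$.

The stabilizer in $W$ of a nonzero vector is a parabolic subgroup. Hence it is trivial or of one of the types
$$A_1,\qquad A_1\times A_1,\qquad A_2,\qquad B_2,\qquad A_2\times A_1,\qquad B_3 .$$
The last type occurs at 24 points of $\mathbb P(E)$, which form two $W$-orbits. We denote by $M\subset\mathbb P(E)$ the complement of these points, and by $E^\circ\subset E$ the complement of the mirrors.

Let $V$ be the 9-dimensional space of traceless symmetric $4\times4$ matrices. Put
$$x\cdot y=\tfrac12(xy^t+yx^t)-\tfrac14(x,y)I\in V,\qquad \iota_x(y)=x\cdot y .$$
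For $x\neq0$ the map $\iota_x:E\to V$ is injective, because a scalar matrix of rank at most 2 is zero. Direct expansion gives $\sum_H\alpha_H(x)^4=3(x,x)^2$. By polarization,
$$\sum_H\alpha_H(x)\alpha_H(y)\,n_Hn_H^t=(x,y)I+xy^t+yx^t .$$
Taking the trace and the traceless part, we get
$$\sum_H\alpha_H(x)\,n_H=6x,\qquad \sum_H\alpha_H(x)\alpha_H(y)\,n_H\cdot n_H=2\,x\cdot y. \tag{1}$$

For a representation $U$ of $W$, the Knizhnik–Zamolodchikov connection on the trivial bundle $E^\circ\times U$ is
$$\nabla=d-\kappa\sum_HP_H\frac{d\alpha_H}{\alpha_H},\qquad P_H=\tfrac12(1-s_H).$$
For any finite reflection group and any $\kappa$, this connection is flat and equivariant ([BMR, §4]). **We take $\kappa=\frac13$.**

Let $\widetilde E$ be the universal cover of $E^\circ$. The Artin group $\mathcal B=\pi_1(E^\circ/W)$ acts on $\widetilde E$, and $\nabla$ has a monodromy representation $\rho_U:\mathcal B\to GL(U)$. An equivariant section of $E^\circ\times U$, written in a flat frame, becomes a $\rho_U$-equivariant map $\widetilde E\to U$. In this way the sections $x$, $x\cdot x$ and $\iota_x$ give equivariant holomorphic maps
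$$z:\widetilde E\to E,\qquad \varphi:\widetilde E\to V,\qquad J:\widetilde E\to\operatorname{Hom}(E,V).$$

We have $P_Hx=\alpha_H(x)n_H$ and $P_H(x\cdot x)=2\alpha_H(x)\,x\cdot n_H-2\alpha_H(x)^2\,n_H\cdot n_H$. Therefore (1) yields
$$\nabla_vx=(1-6\kappa)v=-v,\qquad \nabla_v(x\cdot x)=(2-8\kappa)\,x\cdot v=-\tfrac23\,x\cdot v. \tag{2}$$
In flat frames this gives the two identities on which the construction rests:
$$\varphi=Jz,\qquad d\varphi=\tfrac23\,J\,dz. \tag{3}$$
By (1), the operator $\sum_HP_H$ acts as 6 on $E$ and as 8 on $V$. Hence $z$, $\varphi$ and $J$ are homogeneous of degrees $-1$, $-\frac23$ and $\frac13$ for the action of $\mathbb C$ on $\widetilde E$ which lifts $x\mapsto e^tx$.

The map $z$ is, up to sign, the developing map of [CHL]. We use the following case of [CHL, Theorem 6.2]; see also [De3, §3].

**Theorem A** (Couwenberg–Heckman–Looijenga). *The representation $\rho_E$ preserves a Hermitian form $\langle\ ,\ \rangle$ of signature $(3,1)$ such that $z$ takes values in the cone $C$ of negative vectors. The image $\Gamma$ of $\mathcal B$ in the automorphism group of $B^3=\mathbb P(C)$ is a lattice. The map $[z]$ induces an isomorphism $M/W\cong B^3/\Gamma$. It realizes the universal cover of $\mathbb P(E^\circ)$ as a covering space of the complement in $B^3$ of the preimage of the mirrors.*

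In the notation of [CHL], the irreducible strata of types $A_1,A_2,B_2,B_3$ have $\kappa_L=\frac13,\frac12,\frac23,1$, and $\kappa_0=2$. Thus nothing is blown up, and the points of type $B_3$ give the two cusps. The lattice $\Gamma$ is denoted $\mathcal C(G_{28},3,3)$ in [De2], where it is shown to be arithmetic over the Eisenstein integers.

## §2 Extension across the mirrors

Let $\widetilde C\cong B^3\times\mathbb C$ be the universal cover of $C$, and let $\mathcal M\subset\widetilde C$ be the preimage of the mirrors. By Theorem A and homogeneity, $z$ lifts to a covering map $\widetilde E\to\widetilde C-\mathcal M$. We may therefore regard $J$ and $\varphi$ as multivalued functions on $\widetilde C-\mathcal M$.

**Proposition 1.** *The functions $J$ and $\varphi$ are single-valued and extend holomorphically to $\widetilde C$, and $J$ is injective at every point of $\widetilde C$. Consequently $F=[\varphi]$ is a holomorphic immersion $B^3\to\mathbb P(V)$, equivariant with respect to $\mathcal B$.*

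The proof uses a local normal form for the connection, of the kind employed in [CHL]. Fix $x_0\in E$ with $[x_0]\in M$, and let $W_0$ be its stabilizer. Put
$$\Omega^0=\frac13\sum_{H\ni x_0}P_H\frac{d\alpha_H}{\alpha_H},\qquad \nabla^0=d-\Omega^0,\qquad A=\frac13\sum_{H\ni x_0}P_H .$$
The element $A$ is central in $\mathbb C[W_0]$.

**Lemma 1.** *Let $U=E$ or $V$. The eigenvalues of $A$ on $U$ lie in $[0,\frac56]$. Near $x_0$ there is a $W_0$-equivariant holomorphic function $G_U$ with values in $GL(U)$ such that $G_U(x_0)=1$ and $\nabla\circ G_U=G_U\circ\nabla^0$.*

*Proof.* On an irreducible $W_0$-module $U'$, the element $A$ acts by the scalar $\frac13\sum_{H\ni x_0}\operatorname{rk}(P_H|_{U'})/\dim U'$. The sign character of a subgroup of type $A_2$ or $B_2$ occurs neither in $E$ nor in $V\subset S^2E$, because its anti-invariant polynomials have degree at least 3. On the other irreducible modules the scalar is at most $\frac13$, $\frac12$, $\frac23$ for the types $A_1$, $A_2$, $B_2$ respectively. It is additive for products. This proves the first assertion.

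Write $\nabla=\nabla^0-\beta$ with $\beta$ holomorphic near $x_0$. Let $R$ be the Euler vector field centered at $x_0$, so that $\Omega^0(R)=A$ and $\beta(R)$ vanishes at $x_0$. We solve
$$RG=[A,G]+\beta(R)G,\qquad G(x_0)=1.$$
For the homogeneous components in $x-x_0$ this reads
$$(k-\operatorname{ad}A)G_k=\sum_{j\ge1}\beta(R)_jG_{k-j}.$$
Since $A$ is self-adjoint for a $W_0$-invariant inner product, the first assertion gives $\|(k-\operatorname{ad}A)^{-1}\|\le6$ for all $k\ge1$. So there is a unique formal solution, and it converges by majorization. Uniqueness makes it equivariant.

Now write $G^{-1}\circ\nabla\circ G=d-\Omega$ with $\Omega=\Omega^0+\beta'$. Then $\Omega(R)=A$, and the meromorphic form $\beta'$ is a sum of homogeneous terms $\beta'_k$ of degrees $k\ge1$. Contracting the flatness equation $d\Omega=\Omega\wedge\Omega$ with $R$ gives $L_R\Omega=[A,\Omega]$. Hence $(k-\operatorname{ad}A)\beta'_k=0$ for all $k\geq 1$, and $\beta'=0$. $\square$

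*Proof of Proposition 1.* Let $\Psi$ be a multivalued solution of $d\Psi=\Omega^0\Psi$ with values in the units of $\mathbb C[W_0]$. We normalize it to act as 1 on the trivial representation. By Lemma 1, $G_U\Psi$ is a flat frame for $\nabla$ near $x_0$. Up to constant invertible matrices, every branch of $(z,J)$ near $x_0$ is therefore given by
$$z=\Psi^{-1}G_E^{-1}x,\qquad J=\Psi^{-1}K\Psi,\qquad\text{where } K=G_V^{-1}\,\iota_x\,G_E. \tag{4}$$
The function $K$ is holomorphic and $W_0$-equivariant, and $K(x_0)=\iota_{x_0}$.

Suppose first that $x_0$ lies on a single mirror $H$. Write $x=x'+\alpha n_H$ with $x'\in H$, take $\Psi=\alpha^{P_H/3}$, and put $w=\alpha^{2/3}$. Decompose $K$ into blocks according to the eigenspaces of $s_H$. By equivariance, the diagonal blocks are even in $\alpha$ and the other two are odd. In $J$ the latter are multiplied by $\alpha^{\pm1/3}$. Hence $J$ is holomorphic in $(x',w)$, and the same holds for $z$.

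By (2) we have $dz=-\Psi^{-1}G_E^{-1}dx$. So the Jacobian of $z$ with respect to $(x',\alpha)$ is $\alpha^{-1/3}$ times a unit, and its Jacobian with respect to $(x',w)$ is a unit. Thus $J$ is a holomorphic function of $z$ near $w=0$.

By Theorem A and homogeneity, this shows that every branch of $J$ extends holomorphically across $\mathcal M$ outside an analytic subset of codimension 2 in $\widetilde C$. The complement of that subset is simply connected, so $J$ is single-valued. By Hartogs' theorem it extends to $\widetilde C$. So does $\varphi=Jz$, and (3) holds everywhere.

To prove injectivity, let $x_0$ be any vector with $[x_0]\in M$. Approach it along a ray $x=x_0+tv$ in $E^\circ$, with $t\to0^+$. On this ray $\Psi$ is $t^A$ times a constant. Since $\iota_{x_0}$ is $W_0$-equivariant, $\Psi^{-1}\iota_{x_0}\Psi=\iota_{x_0}$. Moreover $K=\iota_{x_0}+O(t)$, and the eigenvalues of $A$ lie in $[0,\frac56]$. Hence (4) gives
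$$z=x_0+O(t^{1/6}),\qquad J=\iota_{x_0}+O(t^{1/6}).$$
The image of the ray converges in $M/W\cong B^3/\Gamma$, so $[z]$ converges to a point of $B^3$ lying above $[x_0]$. Thus $J$ is injective at a point of $\widetilde C$ above $[x_0]$. By equivariance and homogeneity it is injective at all such points.

In particular $\varphi=Jz$ never vanishes, and $F=[\varphi]$ is well defined on $B^3$. If $d\varphi(v)\in\mathbb C\varphi$, then $Jv\in\mathbb C\,Jz$ by (3), and so $v\in\mathbb Cz$. Hence $F$ is an immersion. $\square$

## §3 The monodromy on harmonic quadrics

Let $s_1,\dots,s_4$ be simple reflections of $W$, numbered along the Dynkin diagram, so that $s_2s_3$ has order 4. By Brieskorn [Br], $\mathcal B$ is generated by corresponding elements $T_1,\dots,T_4$, subject to the braid relations. For $I\subset\{1,2,3,4\}$, the subgroup $\langle T_i:i\in I\rangle$ is the image of the local fundamental group of $E^\circ/W$ at a point of the face of the Weyl chamber of type $I$. We write $\rho=\rho_V$ and $\zeta=e^{2\pi\sqrt{-1}/3}$.

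**Proposition 2.**

(a) *The representation $\rho$ is irreducible and preserves a Hermitian form $h$ of signature $(8,1)$.*

(b) *In a suitable basis of $V$, the matrices of $h$ and of all elements of $\rho(\mathcal B)$ have entries in $\mathbb Z[\zeta]$.*

(c) *The subgroups $\langle T_1,T_2,T_3\rangle$ and $\langle T_2,T_3,T_4\rangle$ have infinite image in $PGL(V)$.*

By Lemma 1 at a general point of a mirror, $\rho(T_i)$ is diagonalizable. Its eigenvalues are $1$ and $-q^2=\zeta$, with multiplicities 6 and 3, where $q=e^{-\pi\sqrt{-1}\kappa/2}=e^{-\pi\sqrt{-1}/6}$. Put
$$e_i=q^{-1}\big(1-\rho(T_i)\big),\qquad \delta=q+q^{-1}=\sqrt3 .$$

**Lemma 2.** *We have $e_1e_3\ne0$, and the following relations hold:*
$$\begin{aligned}
&e_i^2=\delta e_i, && e_ie_j=e_je_i\quad\text{if }|i-j|\ge2,\\
&e_ie_je_i=e_i\quad\text{if }\{i,j\}=\{1,2\}\text{ or }\{3,4\},\qquad && e_ie_je_ie_j=2e_ie_j\quad\text{if }\{i,j\}=\{2,3\}.
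\end{aligned} \tag{5}$$

*Proof.* The relations in the first line are clear. Apply Lemma 1 at a point with stabilizer $W_0=\langle s_i,s_j\rangle$. The restriction of $\rho$ to $\langle T_i,T_j\rangle$ is then the direct sum of the monodromies of $\nabla^0$ on the irreducible $W_0$-constituents $U'$ of $V$.

For $\{i,j\}=\{1,3\}$, both reflections act by $-1$ on the product of their unit normals. Hence $e_1e_3\neq0$.

Now let $i,j$ be adjacent. If $\dim U'=1$, then $U'$ is not the sign character. So on $U'$ both $e_i$ and $e_j$ vanish in type $A_2$, and at least one vanishes in type $B_2$. The relations follow in this case.

If $\dim U'=2$, then $e_i$ and $e_j$ have rank one on $U'$. Therefore $e_ie_je_i=\tau e_i$ and $e_je_ie_j=\tau e_j$, where $\tau=\operatorname{tr}(e_ie_j)$. Substituting $T_i=1-qe_i$ in the braid relation gives
$$(\tau-1)(e_i-e_j)=0\ \text{ in type }A_2,\qquad(\tau-2)(e_ie_j-e_je_i)=0\ \text{ in type }B_2 .$$
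This is valid for the monodromy of $\nabla^0$ on $U'$ for every $\kappa\in[0,\frac13]$, and $\tau$ is analytic in $\kappa$. For small $\kappa$ the operators $e_i,e_j$ do not commute, since $s_i,s_j$ do not. Hence $\tau\equiv1$, respectively $\tau\equiv2$. $\square$

The relations (5) define the generalized Temperley–Lieb algebra of type $F_4$ of Fan [Fa] and Graham [Gr]. The basis below is the monomial basis of one of its cell modules. We derive what we need directly.

*Proof of Proposition 2.* Choose $a\ne0$ in the image of $e_1e_3$, so that $e_1a=e_3a=\delta a$. Define
$$\begin{gathered}
b=e_4a,\qquad c=e_2b,\\
p_1=e_2a,\quad p_2=e_3p_1,\quad p_3=e_4p_2,\qquad r_1=e_3c,\quad r_2=e_2r_1,\quad r_3=e_1r_2 .
\end{gathered} \tag{6}$$
The following table is a formal consequence of (5) and of $e_1a=e_3a=\delta a$. For example, $e_2p_2=\delta^{-1}e_2e_3e_2e_3a=2p_1$.
$$\begin{array}{c|ccccccccc}
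 &a&b&c&p_1&p_2&p_3&r_1&r_2&r_3\\ \hline
e_1&\delta a&\delta b&b&a&\delta a&\delta b&a&r_3&\delta r_3\\
e_2&p_1&c&\delta c&\delta p_1&2p_1&2c&r_2&\delta r_2&r_2\\
e_3&\delta a&a&r_1&p_2&\delta p_2&p_2&\delta r_1&2r_1&2a\\
e_4&b&\delta b&\delta c&c&p_3&\delta p_3&c&\delta c&\delta b
\end{array} \tag{7}$$

Thus the span $V'$ of these nine vectors is invariant, and $e_1e_3V'=\mathbb Ca$. Define a linear form $\lambda_a$ on $V'$ by $e_1e_3v=\lambda_a(v)a$. Following the pattern (6), put $\lambda_b=\lambda_a\circ e_4$, $\lambda_c=\lambda_b\circ e_2$, and so on. From (7) we compute, row by row, the matrix of the values $\lambda_v(v')$ on the nine vectors:
$$\begin{pmatrix}
3&\delta&1&\delta&3&\delta&\delta&2&2\delta\\
\delta&3&\delta&1&\delta&3&1&\delta&3\\
1&\delta&3&\delta&2&2\delta&\delta&3&\delta\\
\delta&1&\delta&3&2\delta&2&2&2\delta&2\\
3&\delta&2&2\delta&6&2\delta&2\delta&4&2\delta\\
\delta&3&2\delta&2&2\delta&6&2&2\delta&3\\
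\delta&1&\delta&2&2\delta&2&3&2\delta&2\\
2&\delta&3&2\delta&4&2\delta&2\delta&6&2\delta\\
2\delta&3&\delta&2&2\delta&3&2&2\delta&6
\end{pmatrix}. \tag{8}$$

This real symmetric matrix is invariant under the involution $a\leftrightarrow c$, $p_i\leftrightarrow r_i$, so it splits into two orthogonal blocks. On the combinations $a-c,\ p_i-r_i$, and on the combinations $\frac12(a+c),\ b,\ \frac12(p_i+r_i)$, these blocks are
$$2\begin{pmatrix}2&0&1&-\delta\\0&1&0&0\\1&0&2&0\\-\delta&0&0&3\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}2&\delta&\delta&\frac52&\frac32\delta\\ \delta&3&1&\delta&3\\ \delta&1&\frac52&2\delta&2\\ \frac52&\delta&2\delta&5&2\delta\\ \frac32\delta&3&2&2\delta&\frac92\end{pmatrix}.$$
Gaussian elimination gives the successive pivots $4,2,3,2$ and $2,\frac32,\frac56,\frac3{20},-\frac12$. So (8) is nondegenerate of signature $(8,1)$. In particular the nine vectors are linearly independent, and $V'=V$.

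(a) Let $h$ be the Hermitian form with matrix (8). The relations (5) are invariant under reversal of words, and $\lambda_a\circ e_1=\lambda_a\circ e_3=\delta\lambda_a$. Hence the forms $\lambda_v$ also obey the table (7), that is, $\lambda_v\circ e_i=\lambda_{e_iv}$. Since the table is real, the $e_i$ are self-adjoint for $h$. Then $\rho(T_i)=1-qe_i$ is unitary, because $(1-qe_i)(1-\bar qe_i)=1$.

If $v'\ne0$, then $\lambda_v(v')\neq0$ for one of the nine vectors $v$. So some word in the $e_i$ sends $v'$ to a nonzero multiple of $a$. As $a$ generates $V$, the representation is irreducible.

(b) Divide the basis into the two sets $\{a,c,p_2,r_2\}$ and $\{b,p_1,r_1,p_3,r_3\}$. In (7), the coefficients lie in $\delta\mathbb Z$ within a set and in $\mathbb Z$ between the two sets. In (8) the opposite holds. Multiply the vectors of the second set by $q$. Since $q^{\pm2}$ and $q^{\pm1}\delta$ belong to $\mathbb Z[\zeta]$, the new matrices of $qe_i$ and of $h$ have entries in $\mathbb Z[\zeta]$. As $\rho(T_i)^{-1}=\rho(T_i)^2$, this proves (b).

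(c) By (7), $V_0=e_1V+e_2V+e_3V$ is the hyperplane spanned by the basis vectors other than $p_3$. The vector
$$\nu=2a-2\delta p_1+2p_2-2\delta r_1+3r_2-\delta r_3\in V_0$$
is killed by $e_1,e_2,e_3$. By self-adjointness, the common kernel of these three operators is $V_0^\perp$, so it equals $\mathbb C\nu$.

If $\langle T_1,T_2,T_3\rangle$ had finite image in $PGL(V)$, then $V_0$ would have an invariant complementary line. That line would be killed by $e_1,e_2,e_3$, and hence would equal $\mathbb C\nu\subset V_0$. This is a contradiction. The second subgroup is treated in the same way, since (7) is symmetric under $e_i\leftrightarrow e_{5-i}$, $a\leftrightarrow c$, $p_i\leftrightarrow r_i$. $\square$

## §4 Passage to quotients of finite volume

We identify $B^8$ with the set of $h$-negative lines in $V$.

**Proposition 3.** *The immersion $F$ maps $B^3$ into $B^8$.*

*Proof.* Consider on $\widetilde C$ the real-analytic function
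$$u=\frac{h(\varphi,\varphi)}{|\langle z,z\rangle|^{2/3}} .$$
It is homogeneous of degree 0, and both Hermitian forms are $\mathcal B$-invariant. So $u$ is a $\Gamma$-invariant function on $B^3$. We first show that $u\le0$.

Every point of $M$ lies on a projective plane $\Pi\subset\mathbb P(E)$ which avoids the 24 deleted points. Let $S\subset B^3$ be the preimage of the image of $\Pi$ in $M/W\cong B^3/\Gamma$. Then $S$ is an analytic set of pure dimension 2 and $S/\Gamma$ is compact. Hence $u|_S$ attains its maximum at some point $z_0$. Suppose that $u(z_0)>0$.

Identify $B^3$ with a holomorphic section of $\widetilde C$ on which $|\langle z,z\rangle|=1-\|z\|^2$ in the usual coordinates. The vector $\varphi(z_0)$ is $h$-positive, so its orthogonal complement contains a negative vector. Because $h$ has exactly one negative direction, we can write
$$h(v,v)=\sum_{j=1}^8|\mu_j(v)|^2-|\mu_0(v)|^2$$
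with linear forms $\mu_j$ such that $\mu_0(\varphi(z_0))=0$. Since $\dim S=2$, the set $S\cap\{\mu_0\circ\varphi=0\}$ contains a germ of analytic curve through $z_0$. On this curve,
$$\log u=\log\sum_{j=1}^8|\mu_j\circ\varphi|^2-\tfrac23\log(1-\|z\|^2).$$
The right-hand side is strictly plurisubharmonic near $z_0$, so it has no local maximum on the curve. This contradiction proves that $u\le0$.

Thus $F$ takes values in the closed ball. Being nonconstant, it takes values in the open ball by the maximum principle. $\square$

*Proof of Theorem 1.* The linear span of the values of $\varphi$ is $\rho$-invariant. By Proposition 2(a) it is all of $V$. Hence $F(B^3)$ lies in no hyperplane, and in particular $F$ is not totally geodesic.

Suppose that $g\in\mathcal B$ acts trivially on $B^3$. Then $\rho(g)$ fixes every point of the connected set $F(B^3)$. This set therefore lies in a single eigenspace, and $\rho(g)$ is scalar. So $\rho$ induces a homomorphism $\Phi:\Gamma\to\operatorname{Aut}(B^8)$ for which $F$ is equivariant.

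By Proposition 2(b), the image of $\Phi$ lies in $\Lambda=PU(h,\mathbb Z[\zeta])$. This group is a lattice by the theorem of Borel and Harish-Chandra. Using Selberg's lemma, choose torsion-free subgroups of finite index $\Lambda'\subset\Lambda$ and $\Gamma'\subset\Phi^{-1}(\Lambda')$. By Propositions 1 and 3, $F$ descends to a holomorphic immersion $f:X\to Y$.

We show that $f$ is proper. The two ends of $B^3/\Gamma\cong M/W$ correspond to the two orbits of points of type $B_3$. The two subgroups in Proposition 2(c) are represented by loops in arbitrarily small neighborhoods of these ends. Hence their images in $\Gamma$ lie, up to conjugacy, in the respective cusp groups. It follows that every cusp group of $\Gamma'$ contains an element $\gamma$ with $\Phi(\gamma)\ne1$.

The cross-section of a cusp is compact. So a sequence in $X$ tending to the cusp has lifts $z_k\in B^3$ with $d(z_k,\gamma z_k)\to0$. By the Schwarz Lemma, $d\big(F(z_k),\Phi(\gamma)F(z_k)\big)\to0$. Thus the injectivity radius of $Y$ tends to zero along the image sequence, which therefore leaves every compact set. This proves properness.

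A subgroup of $\operatorname{Aut}(B^8)$ which is not Zariski dense fixes a point of the closed ball or preserves a proper totally geodesic submanifold. Such a submanifold is a complex or a real hyperbolic subspace (cf. [CG]). For $\Phi(\Gamma)$, irreducibility excludes every case except that of a real hyperbolic 8-space. In that case a scalar multiple of $\rho(T_1)$ would be real. This is impossible, because its eigenvalues $1$ and $\zeta$ have different multiplicities and a non-real ratio. So $\Phi(\Gamma)$ is Zariski dense, and so is its finite-index subgroup $f_*\Gamma'$.

Finally, the function $u$ is negative by Proposition 3 and descends to $X$. Its definition gives
$$f^*\omega_Y=\tfrac23\,\omega_X-\tfrac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\log(-u),$$
which is the last assertion. $\square$

**Remarks.**

1) Replacing $h$ by its orthogonal sum with a standard positive definite form over $\mathbb Z[\zeta]$, and passing to finite covers, one obtains proper holomorphic immersions of threefolds which are not totally geodesic into ball quotients of finite volume of every dimension $N\ge8$. By [To] there are none for $N\le5$. For three-dimensional domains of finite volume, only the cases $N=6$ and $N=7$ are left undecided.

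2) The method of Cao–Mok starts from the vanishing of a power of the class $[\omega_X-f^*\omega_Y]$, which Feder's identity forces when the normal bundle has small rank. In our example this class is the Kähler class $\frac13[\omega_X]$. It plays the role of the hyperplane class for the quadratic Veronese map.
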